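\documentclass[a4paper,11pt]{amsart}
\usepackage{enumitem,amsmath,amssymb,amsthm,mathtools,hyperref}
\usepackage[capitalize]{cleveref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\pd}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hev}{H^{\mathrm{ev}}}
\newcommand{\HdR}{H^1_{\mathrm{dR}}}
\newcommand{\PD}{k\langle\!\langle z\rangle\!\rangle}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mthm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

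\title{Lagrangian homology spheres and complex multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the number of Maslov index $2$ discs on a Lagrangian rational homology sphere in a Fano threefold of Picard rank one is either an eigenvalue of quantum multiplication by $c_1$ or a point of complex multiplication on the mirror modular curve. In a given threefold only finitely many numbers can occur. In $\CP^3$ the only possibilities are $0$ and $\pm3$, which are realised by $\RP^3$ and the Chiang Lagrangian, and no prime larger than $7$ divides the order of the first homology. The proof extracts a congruence at almost every prime from the \emph{vanishing} of Floer cohomology.
\end{abstract}

\maketitle

\section{Introduction}

A Lagrangian rational homology sphere in a Fano threefold is automatically monotone, so there is a well-defined number $w$ of index $2$ holomorphic discs through a generic point of it. The homogeneous examples studied by Evans--Lekili \cite{EL} and Smith \cite{SmPlat,SmCase} have a curious arithmetic. Their Floer cohomology vanishes in characteristic $0$ but survives at isolated primes such as $2$, $3$, $5$ and $7$, modulo which $w$ becomes an eigenvalue of quantum multiplication by $c_1$. It is natural to ask which disc counts, and hence which primes, are possible for an arbitrary Lagrangian of this kind. The usual tools give no answer, because they start from non-zero Floer cohomology. In this paper we show that the answer is governed by complex multiplication of elliptic curves.

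\subsection{Setup}
\label{sscSetup}

Let $(X,\omega)$ be a closed connected symplectic $6$-manifold with $[\omega]=c_1$, and let $L\subset X$ be a closed Lagrangian with the rational homology of $S^3$. We equip $L$ with an orientation, a spin structure and a character $\rho:H_1(L;\Z)\to\C^\times$, and call the result a \emph{brane} $L^\flat$. The values of $\rho$ generate a cyclotomic field $\Q(\rho)$. The brane is \emph{real} if $\Q(\rho)=\Q$, for example if $\rho$ is trivial. It is \emph{narrow} over a field if its self-Floer cohomology vanishes there.

Two numbers are attached to $L^\flat$. The first is the count $w\in\Z[\rho]$ of index $2$ discs through a generic point, weighted by $\rho$. The second is the coefficient $\delta\in\Q(\rho)$ of the differential $H^3(L)\to H^0(L)$ in the Oh spectral sequence. The brane is narrow over $\C$ exactly when $\delta\neq0$.

We write $M$ for quantum multiplication by $c_1$ on the even cohomology $\Hev(X)$, with the Novikov variable set to $1$, and $\gr$ for the operator which multiplies $H^{2i}(X)$ by $i$. If $X$ is a Fano threefold of Picard rank one then
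\[
P(\lambda)=\det(\lambda-M)
\]
is a quartic. By work of Golyshev \cite{Gol}, the regularised quantum differential equation of such an $X$ is the symmetric square of the Picard--Fuchs equation of a family of elliptic curves $E_\lambda$, defined up to isogeny for $P(\lambda)\neq0$. We recall this in \cref{sscModular}. For $\CP^3$ we have $P=\lambda^4-256$ and $E_\lambda=\C/(\Z+\tau\Z)$, where
\begin{equation}
\label{eqHaupt}
\lambda^4=\frac{(h+64)^2}{h},\qquad h=\left(\frac{\eta(\tau)}{\eta(2\tau)}\right)^{24}.
\end{equation}

`Almost all' means all but finitely many, and $p$ always denotes the residue characteristic of a prime ideal $\fp$.

\subsection{Main results}

No symmetry is assumed of $L$ in any of what follows.

\begin{mthm}[\cref{thmCM}]
\label{mCM}
Let $X$ be a Fano threefold of Picard rank one, and let $L^\flat$ be a brane with $P(w)\neq0$. Then $P(w)/\delta^2$ is a negative rational number, and $E_w$ has complex multiplication by an order in
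\[
\Q\Big(\sqrt{P(w)/\delta^2}\Big).
\]
In particular every real brane satisfies $P(w)\leq0$.
\end{mthm}

For the four Platonic Lagrangians of \cite{EL,SmPlat} these fields are $\Q(\sqrt{-7})$, $\Q(\sqrt{-11})$, $\Q(\sqrt{-19})$ and $\Q(\sqrt{-43})$; see \cref{sscExamples}. The theorem also holds for $(\CP^1)^3$, where it applies to the Lagrangian $\mathrm{SO}(3)$ of \cite{SmCase}. The closest earlier results we know are the Auroux--Kontsevich--Seidel lemma, which says that $P(w)=0$ when $L^\flat$ is \emph{not} narrow, and Tonkonog's theorem \cite{Ton} relating the disc potential of a monotone \emph{torus} to the quantum period.

\begin{mthm}[\cref{thmFinite}]
For each such $X$, the number $w$ takes only finitely many values as $L^\flat$ ranges over all branes on all Lagrangian rational homology spheres. There is a finite set of primes, depending only on $X$, outside which every brane with $P(w)\neq0$ is narrow.
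\end{mthm}

In \cref{secCP3} we determine the real values exactly for projective space, and deduce a topological restriction.

\begin{mthm}[\cref{thmCP3,thmH1}]
\label{mCP3}
Let $L\subset\CP^3$ be a Lagrangian rational homology sphere, with any spin structure and the trivial character.
\begin{enumerate}[label=(\roman*)]
\item The number of index $2$ discs through a generic point is $0$ or $\pm3$.
\item $L$ is narrow over every field whose characteristic is not $2$, $5$ or $7$.
\item The order of $H_1(L;\Z)$ has no prime factor larger than $7$.
\end{enumerate}
\end{mthm}

Part (i) is sharp, since $\RP^3$ has $w=0$ and the Chiang Lagrangian \cite{Ch} has $w=\pm3$ \cite{EL}. Seidel \cite{Sei} showed that the order of $H_1(L;\Z)$ is even, and Konstantinov--Smith \cite{KS} showed that $L$ is homotopy equivalent to $\RP^3$ if its minimal Maslov number is $4$. For minimal Maslov number $2$ we know of no earlier bound on $w$, on the characteristic, or on the torsion primes. We do not settle whether the prime $7$ really occurs.

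All of this comes from the following congruences, proved in \cref{secEquivariant}. They need no hypothesis on $X$ beyond monotonicity.

\begin{mthm}[\cref{thmCong}]
\label{mCong}
Suppose $w$ is not an eigenvalue of $M$. Then the equation
\begin{equation}
\label{eqQDE}
(M-\lambda)S'=(\gr-1)S
\end{equation}
has a solution $S\in\Hev(X;\Q(\rho))[[\lambda-w]]$ such that $s=\int_X(M-\lambda)S$ satisfies $s(w)=0$ and $s'(w)=1/\delta$, and such that modulo almost all primes $\fp$
\[
s^{(2p-1)}(w)\equiv s'(w)^p\qquad\text{and}\qquad s^{(j)}(w)\equiv0\quad\text{for all }j\geq2p.
\]
\end{mthm}

The unit in the Floer complex has a primitive with a double pole in the Novikov variable. We insert $p$ copies of this primitive around a $\Z/p$-symmetric disc. The output solves \eqref{eqQDE} modulo $\fp$, and it has a pole of order at most $2p$, which forces it to terminate. In \cref{secCurvature,secCM} we turn this into an endomorphism of $\HdR(E_w)$ commuting with Frobenius modulo almost all primes, and conclude by a theorem of Bost.

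The geometric step is modelled on Seidel--Wilkins' proof that quantum Steenrod operations are covariantly constant \cite{SW}. Equivariant open--closed maps for $\Z/p$ were introduced by Chen \cite{Chen}, and the link between such operations and $p$-curvature is due to Lee \cite{Lee}. In characteristic $0$, differential equations for disc counts on homology spheres come from the open WDVV equations of Solomon--Tukachinsky \cite{ST}, which were applied to the Chiang Lagrangian in \cite{HKSSS}. We do not use those equations.

\section{Floer-theoretic prerequisites}

\subsection{The pearl complex}
\label{sscPearl}

Fix a Morse function on $L$ with a single minimum $e$ and a single maximum $x_0$, a generic metric, and a generic compatible almost complex structure $J$. We use the pearl complex of Biran--Cornea \cite{BCQS}, oriented as in \cite[Appendix A]{BCEG} and graded cohomologically. The Novikov variable $T$ has degree $2$, and a configuration of Maslov index $2n$ and boundary $\gamma$ has weight $T^n\rho(\gamma)$. It is important that we do not invert $T$ in the definition. The differential is
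\[
d=d_0+Td_1+T^2d_2,
\]
where $d_0$ is the Morse differential, and $de=0$.

The element $d_1x_0$ is a Morse cocycle of degree $2$. After inverting $|H_1(L;\Z)|$ it can be written as $-d_0x_1$, and then
\begin{equation}
\label{eqPrimitive}
x=x_0+Tx_1\quad\text{satisfies}\quad dx=\delta T^2e.
\end{equation}
Over a field in which $|H_1(L;\Z)|$ and $\delta$ are invertible, the complex becomes acyclic on inverting $T$.

Over any field, the filtration by powers of $T$ gives the Oh spectral sequence, which is multiplicative. On $H^1(L)$ its first differential is, up to sign, evaluation on the weighted sum of the boundaries of the discs counted by $w$ \cite[Section 6.1]{BCQS}.

By a \emph{leg} from a critical point $y$ we mean a pearly trajectory which starts at $y$ and whose last flowline stops at an arbitrary point of $L$. Legs of index $2n$ form a space of virtual dimension $3-|y|+2n$. For $n=0$, the legs from $e$ sweep out a dense open subset of $L$, and the only leg from $x_0$ is constant.

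\subsection{The eigenvalue constraint}

\begin{lem}[{Auroux--Kontsevich--Seidel \cite[Section 6]{Aur}, \cite[Lemma 2.7]{She}}]
\label{lemAKS}
If $L^\flat$ is not narrow over a field of characteristic other than $2$, then every polynomial satisfied by $c_1$ in quantum cohomology over that field, with $T=1$, vanishes at $w$.\hfill$\qed$
\end{lem}

In particular $\delta\neq0$ whenever $w$ is not an eigenvalue of $M$.

\section{Equivariant discs}
\label{secEquivariant}

In this section $X$ is as in \cref{sscSetup}, with no further assumptions, and $\delta\neq0$. We prove

\begin{prop}
\label{propMain}
There is a class $S_0\in\Hev(X;\Q(\rho))$ with
\[
\int_XS_0=1/\delta\qquad\text{and}\qquad\int_X(M-w)S_0=0
\]
which has the following property. For almost all $\fp$, with residue field $k$, the reduction of $S_0$ extends to a sequence $S_0,S_1,\dots$ in $\Hev(X;k)$ satisfying
\begin{equation}
\label{eqRec}
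(M-w)S_{j+1}=(j-1+\gr)S_j,
\end{equation}
such that $\int_XS_{2p-2}=\delta^{-p}$ and $\int_XS_j=0$ for $j\geq2p-1$.
\end{prop}

\subsection{Choices independent of the prime}
\label{sscChoices}

Take a generic section of $\Lambda^3_\C TX$ which restricts to a positive real volume element along $L$. Its zero set is an oriented submanifold $D\subset X\setminus L$, dual to $c_1$, which has intersection number $n$ with every disc of index $2n$.

Choose generic pseudocycles representing a basis of the even rational homology of $X$, including a point and $X$ itself. We call these \emph{test cycles}. For a test cycle $a$ let $Z_0(a)=a\cap D$. For $c\geq1$ let $Z_c(a)$ be the pseudocycle swept out by the third marked point of simple $J$-holomorphic spheres of Chern number $c$ whose first two marked points lie on $a$ and $D$. Then $\sum_cT^cZ_c(a)$ represents $c_1*a$. For each $Z_c(a)$ of dimension at most $6$, choose a bordism $B_c(a)$, with rational coefficients, to a linear combination of test cycles \cite{Zin}.

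Index $2$ discs sweep out a set of dimension at most $4$, and spheres of Chern number $1$ a set of dimension at most $2$. We may therefore arrange the following.
\begin{enumerate}[label=(\alph*)]
\item\label{itA} The test cycles of dimension at most $2$ avoid $L$, as do the arcs $B_0(a)$ for $\dim a=2$.
\item\label{itB} The test point avoids $D$, the index $2$ discs, and the spheres of Chern number $1$. For this cycle $Z_0$ and $Z_1$ are empty, and we take $B_0$ and $B_1$ to be empty.
\end{enumerate}

We consider maps $u$ from the closed unit disc to $X$, with boundary on $L$, which satisfy $\bar\pd_Ju=\nu(\cdot,u)$. The inhomogeneous term $\nu$ is supported in a fixed annulus disjoint from the centre and the boundary. By Gromov compactness and the regularity of constant discs, all sufficiently small $\nu$ have the following properties.
\begin{enumerate}[label=(\alph*),resume]
\item\label{itC} There are no solutions of negative index. The solutions of index $0$ are nearly constant, form a regular copy of $L$, and miss the cycles and arcs in \ref{itA}. The solutions of index $2$ miss the test point.
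\end{enumerate}
We only use such terms, and we fix a generic one $\nu_*$.

\subsection{Three operations}

Fix $\fp$, with $p$ odd, modulo which $\delta$ and $|H_1(L;\Z)|$ are invertible, the test cycles form a basis, and the coefficients of the $B_c(a)$ are defined. Let $C$ be the pearl complex over $k[T]$.

Let $G=\Z/p$ act on the disc by rotation and freely on $S^\infty$. Cut the disc into $p$ equal sectors, numbered so that the boundary arc of sector $j$ has midpoint $\zeta_j=e^{2\pi ij/p}$. Let $r$ be one of the two radii bounding sector $0$, and let $g\in G$ be the generator which carries the other one to $r$. In $k[G]$ we have
\[
N\coloneqq1+g+\dots+g^{p-1}=(g-1)^{p-1}.
\]
Give $S^\infty$ its standard equivariant cell structure, as in \cite{SW}, with cells $g^j\Delta_m$ of dimension $m$ and
\[
\pd\Delta_{2i+1}=(g-1)\Delta_{2i},\qquad\pd\Delta_{2i+2}=N\Delta_{2i+1}.
\]
Place $\Delta_m$ in degree $-m$ and set
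\[
A=C_*(S^\infty;k)\otimes C^{\otimes p},
\]
where the tensor power is over $k[T]$. We write $\pd$ for the total differential. The group $G$ acts diagonally, permuting the copies of $C$ with Koszul signs.

Choose a generic $G$-equivariant family of small inhomogeneous terms $\nu_v$, for $v\in S^\infty$, equal to $\nu_*$ at $\Delta_0$. Given a cell $\Delta$, critical points $y_0,\dots,y_{p-1}$ and a test cycle $a$, a \emph{configuration} consists of:
\begin{itemize}
\item a point $v\in\Delta$;
\item a solution $u$ of the $\nu_v$-perturbed equation with $u(0)\in a$, called the \emph{central disc};
\item for each $j$, a leg from $y_j$ to $u(\zeta_j)$.
\end{itemize}
Configurations of total index $\mu$ have virtual dimension $\dim\Delta+\dim a+\mu-3-\sum|y_j|$. We define three $k[T]$-linear maps $A\to\Hev(X;k)[T]$ by specifying the value on $a$ of the image of $\Delta\otimes y_0\otimes\dots\otimes y_{p-1}$. All counts are weighted as in \cref{sscPearl}.
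\begin{itemize}
\item $\Phi$, of degree $3$, counts rigid configurations.
\item $I$, of degree $3$, counts the same configurations, each multiplied by the intersection number of $D$ with the union of sector $0$ and the discs of leg $0$.
\item $R$, of degree $4$, counts rigid pairs consisting of a configuration and a point $q\in r$ with $u(q)\in D$. To this we add the counts of rigid configurations in which $a$ is replaced by $T^cB_c(a)$.
\end{itemize}
By \ref{itC}, no negative powers of $T$ appear.

A dot will denote the derivation $T\pd_T$, applied to the coefficients of a chain or the matrix entries of a map. Thus $\dot d=Td_1+2T^2d_2$, and this anticommutes with $d$. We write $\dot d_{(j)}$ for its action on the $j$th copy of $C$ in $A$.

\begin{lem}
\label{lemRelations}
There is a sign $\eps$, depending only on orientation conventions, such that
\begin{gather}
\Phi g=\Phi,\qquad\Phi\pd=0,\qquad IN=\dot\Phi,\label{eqRel1}\\
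R\pd=(c_1{*}-wT)\Phi,\label{eqRel2}\\
R(g-1)=\eps\big(I\pd+\Phi\dot d_{(0)}\big).\label{eqRel3}
\end{gather}
Moreover $R$ and $I$ vanish on $\Delta\otimes e^{\otimes p}$ whenever $\dim\Delta>0$.
\end{lem}

\begin{proof}
We begin with transversality and compactness. Allowing $\nu$ to vary makes the universal moduli space of central discs regular, and makes evaluation at any finite set of distinct points a submersion. Since $G$ acts freely on $S^\infty$, equivariance does not restrict these variations. The central disc may therefore be taken transverse to all of the constraints, including the product of the $p$ spaces of legs. In particular we need no condition relating the discs in different legs.

A leg whose discs are not simple and distinct can be replaced by one with the same endpoints and index smaller by at least $2$, as in \cite[Section 3]{BCQS}. The same reduction applies to multiply covered spheres, and deleting a bubble which carries no constraint also lowers the index by at least $2$. None of these phenomena occurs in the spaces of dimension $0$ and $1$ that we use. The remaining degenerations are described by the usual gluing theorems for flowlines, for one boundary node \cite[Section 4]{BCQS}, and for one interior node \cite[Chapter 10]{MS}. We orient spaces of configurations as fibre products, and the spaces of pairs using the coorientation of $D$.

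Rotation of the central disc gives $\Phi g=\Phi$. The operator $IN$ weights a configuration by its total intersection number with $D$. This is half its index, so $IN=\dot\Phi$.

Now consider a $1$-dimensional space of configurations. The ends at which a disc bubbles off at $\zeta_j$ are matched with those at which the last flowline of leg $j$ shrinks to a point, and there are similar matchings inside each leg. After gluing these we have a compact $1$-manifold. Its boundary consists of configurations with $v\in\pd\Delta$ and configurations with a broken leg, so $\Phi\pd=0$.

Along this $1$-manifold, the weight used to define $I$ is locally constant, except when one of the two radii bounding sector $0$ crosses $D$. Its signed number of jumps is $\eps R(g-1)$, because the bordism terms in $R$ are $G$-invariant and cancel. The signed sum of its boundary values is $I\pd+\Phi\dot d_{(0)}$, where the second term is the contribution of discs which have broken off leg $0$. Equating the two gives \eqref{eqRel3}.

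For \eqref{eqRel2}, consider a $1$-dimensional space of pairs. Besides the two kinds of boundary point just discussed, $q$ can reach either end of $r$. When $q$ reaches the centre, either $u(0)$ lies in $a\cap D$ or a simple sphere meeting $a$ and $D$ bubbles off there. These ends count configurations with $u(0)$ on $\sum_cT^cZ_c(a)$. The $1$-dimensional spaces with $u(0)$ on $B_c(a)$ convert this count into $c_1*\Phi$, at the cost of the bordism terms in $R\pd$. When $q$ reaches the boundary it must lie on a non-constant bubble, since $D$ misses $L$. For dimension reasons the bubble is a single disc of index $2$, attached to a rigid configuration at a generic point of $L$. Each such disc has intersection number $1$ with $D$, so these ends contribute $wT\Phi$. They occur with the opposite sign, exactly as in the proof of \cref{lemAKS}. This gives \eqref{eqRel2}, once the overall sign of $R$ is chosen suitably.

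Finally, if $\dim\Delta>0$ then the images of $\Delta\otimes e^{\otimes p}$ under $R$ and $I$ have even degree less than $4$. They are therefore determined by terms of index $0$ on test cycles of dimension at most $2$, and terms of index $2$ on the test point. There are none, by \ref{itB} and \ref{itC}.
\end{proof}

\subsection{A primitive of the unit}
\label{sscPrimitive}

Now invert $T$, and put $\xi=x/(\delta T^2)$. By \eqref{eqPrimitive} we have $d\xi=e$, so $V=ke\oplus k\xi$ is an acyclic complex over $k$. Hence $C_*(S^\infty;k)\otimes V^{\otimes p}$ is acyclic too. Starting from
\[
Y_0=\Delta_0\otimes\xi\otimes e^{\otimes(p-1)},
\]
we can inductively find elements $Y_m$ of this complex, of degree $-m-1$, with
\begin{align*}
\pd Y_{2i}&=\Delta_{2i}\otimes e^{\otimes p}-NY_{2i-1},\\
\pd Y_{2i+1}&=\Delta_{2i+1}\otimes e^{\otimes p}-(g-1)Y_{2i},
\end{align*}
where $Y_{-1}=0$. Indeed, at each stage the right-hand side is a cycle. We choose the $Y_m$ once and for all as expressions in $e$ and $\xi$ with coefficients in $\F_p$, independently of $X$ and $L^\flat$. Define
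\[
\sigma_i=\Phi(Y_{2i})\in T^{-2p}\Hev(X;k)[T].
\]
This has degree $2-2i$. The bound on its pole holds because each monomial in $Y_{2i}$ contains at most $p$ copies of $\xi$.

\begin{lem}
\label{lemFlat}
We have $(c_1{*}-wT)\sigma_0\in\Hev(X;k)[T]$, and for all $i\geq0$
\[
(c_1{*}-wT)\sigma_{i+1}=\eps\,\dot\sigma_i.
\]
\end{lem}

\begin{proof}
By \eqref{eqRel2}, the first expression is $R(\Delta_0\otimes e^{\otimes p})$. For the second, let $Y=(g-1)^{p-2}Y_{2i+1}$. \Cref{lemRelations} gives
\begin{align*}
(c_1{*}-wT)\sigma_{i+1}&=R\pd Y_{2i+2}=-R(g-1)Y=-\eps\big(I\pd Y+\Phi\dot d_{(0)}Y\big)\\
&=\eps\big(\dot\Phi Y_{2i}-\Phi\dot d_{(0)}Y\big)=\eps\big(\dot\sigma_i-\Phi Z\big),
\end{align*}
where $Z=\dot Y_{2i}+\dot d_{(0)}Y$. It remains to show that $\Phi Z=0$.

We compute in the complex of $G$-coinvariants of $A[T^{-1}]$. There the image of $N$ vanishes, since $p=0$ in $k$. Differentiating the formula for $\pd Y_{2i}$ gives
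\[
\pd\dot Y_{2i}=-\sum_j\dot d_{(j)}Y_{2i}=-\dot d_{(0)}NY_{2i}.
\]
Since $\dot de=0$, we also have
\[
\pd\dot d_{(0)}Y=-\dot d_{(0)}\pd Y=\dot d_{(0)}NY_{2i}.
\]
So $Z$ is a cycle in the coinvariants. This complex is acyclic, as one sees by filtering by cell dimension and using the acyclicity of $C[T^{-1}]$. Thus $Z$ is a boundary there, and $\Phi Z=0$ by \eqref{eqRel1}.
\end{proof}

\begin{proof}[Proof of \cref{propMain}, up to a constant]
Let $S_j=(-\eps)^j\sigma_j|_{T=1}$. By homogeneity $\dot\sigma_j=(1-j-\gr)\sigma_j$, so \cref{lemFlat} gives \eqref{eqRec}.

An input $e$ imposes no constraint on a rigid configuration. Hence $\delta T^2\sigma_0$ is the count of $\nu_*$-perturbed discs with a single leg, running from $x$ to $u(1)$. This count is independent of $\fp$ and defines a class over $\Q(\rho)$. Its $T^0$ term is the point class, so $\int_XS_0=1/\delta$. The class $(c_1{*}-wT)\sigma_0$ has degree $4$ and no pole, so it has no component in $H^6(X)$. Therefore $\int_X(M-w)S_0$ vanishes modulo almost all primes, and so is zero.

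The component of $\sigma_j$ in $H^6(X)$ is a multiple of $T^{-2-j}$, so it vanishes for $j\geq2p-1$. For $j=2p-2$ it is a multiple of $T^{-2p}$, and only the terms of $Y_{4p-4}$ containing $\xi^{\otimes p}$ contribute. Their sum in the coinvariants is a universal multiple of $\Delta_{3p-3}\otimes\xi^{\otimes p}$. Therefore $\int_XS_{2p-2}$ is a universal multiple of $\delta^{-p}$ times the number of index $0$ solutions over $\Delta_{3p-3}$ with $u(\zeta_j)=x_0$ for all $j$.

These solutions are nearly constant, so we may work in coordinates centred at $x_0$. For each $v$ there is a unique nearly constant solution with $\sum_ju(\zeta_j)=0$. Its values at the $\zeta_j$ define an equivariant map from $S^\infty$ to the sum of three copies of the reduced real regular representation of $G$. We are counting the zeros of this map over $\Delta_{3p-3}$. Modulo $p$ the answer is the Euler class of the representation, which is again universal. We conclude that
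\[
\int_XS_{2p-2}=\kappa_p\,\delta^{-p}
\]
for some $\kappa_p\in\F_p$ which is independent of $X$ and $L^\flat$. We show next that $\kappa_p=1$ for almost all $p$.
\end{proof}

\subsection{Worked example: $\RP^3$}

Take $\RP^3\subset\CP^3$ with the trivial character. Its minimal Maslov number is $4$, so $w=0$. The operator $M$ is four times the cyclic permutation of the powers of the hyperplane class, so $w$ is not an eigenvalue and $\delta\in\Q^\times$. Applying \eqref{eqRec} four times gives
\[
\int_XS_{j+4}=\Big(\frac{j+2}{4}\Big)^4\int_XS_j.
\]
Put $n=(p-1)/2$, so that $\tfrac12+i\equiv-(n-i)$ modulo $p$. By the theorems of Wilson and Fermat,
\[
\int_XS_{2p-2}=\delta^{-1}\prod_{i=0}^{n-1}\big(\tfrac12+i\big)^4=\delta^{-1}(n!)^4=\delta^{-p}
\]
in $\F_p$. Hence $\kappa_p=1$ for almost all $p$, and the proof of \cref{propMain} is complete.

\begin{thm}
\label{thmCong}
\Cref{mCong} holds.
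\end{thm}

\begin{proof}
The recursion \eqref{eqRec} says that $S=\sum_jS_j(\lambda-w)^j/j!$ solves \eqref{eqQDE}. Since $M-w$ is invertible, it determines the $S_j$ over $\Q(\rho)$ from $S_0$. For almost all $\fp$ these are $\fp$-integral and reduce to the sequence of \cref{propMain}. Finally
\[
s'=\int_X(\gr-2)S=\int_XS,
\]
so $s^{(j+1)}(w)=\int_XS_j$.
\end{proof}

\section{The $p$-curvature}
\label{secCurvature}

From now on $\pd$ denotes $d/d\lambda$, and $z=\lambda-w$.

\subsection{Modular threefolds}
\label{sscModular}

Suppose that $M$ preserves the span of the classical powers $1,c_1,c_1^2,c_1^3$, as it does in Picard rank one. Let $P$ be its characteristic polynomial on this span, and write
\[
Mc_1^i=c_1^{i+1}+\sum_{j\leq i}a_{ji}c_1^j.
\]
We have $a_{00}=0$, and $a_{ji}=a_{3-i,3-j}$ because $M$ is self-adjoint.

For a solution $S$ of \eqref{eqQDE} put $s_i=\int_XS\smile c_1^i$. Then
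\[
s_{i+1}'+\sum_{j\leq i}a_{ji}s_j'-\lambda s_i'=(2-i)s_i.
\]
We know that $s_0=s'$ and $s=s_1-\lambda s_0$, so $s_1=(\lambda s)'$. The equation for $i=1$ gives $s_2'=(Us)'$, where $U$ is the operator $(\lambda-a_{11})\pd\lambda-a_{01}\pd$. The equation for $i=2$ then gives $s_3'$. Differentiating the equation for $i=3$ we find $\cD_3s=0$, where
\[
\cD_3=-U^*\pd U-a_{12}\lambda\pd^3\lambda-a_{02}(\lambda\pd^3+\pd^3\lambda)-a_{03}\pd^3
\]
and $U^*$ is the formal adjoint. This is Golyshev's equation of type D3 \cite{Gol}. The operator is anti-self-adjoint with leading coefficient $P$, so
\[
\cD_3=P\pd^3+\tfrac32P'\pd^2+\big(\tfrac12P''+4Q\big)\pd+2Q'
\]
for a polynomial $Q$. In other words, it is the symmetric square of
\[
\cD_2=P\pd^2+\tfrac12P'\pd+Q.
\]
The first formula for $\cD_3$ also shows that $Q$ has leading term $\lambda^2/4$, and that
\begin{equation}
\label{eqLeading}
\cD_3(\lambda^n)=(n+1)^3\lambda^{n+1}+\text{terms of lower degree}.
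\end{equation}

\begin{defn}
We call $X$ \emph{modular} if $M$ preserves the above span, and there are functions $t(\lambda)$ and $\gamma(\lambda)$, algebraic over $\Q(\lambda)$ and with $t$ non-constant, such that the solutions of $\cD_2$ are spanned by the periods of $\gamma\,dx/y$ on the curve
\[
E_\lambda:\ y^2=x(x-1)(x-t(\lambda)).
\]
\end{defn}

All seventeen families of Fano threefolds of Picard rank one are modular \cite{Gol}; the parametrisations are tabulated in \cite{GZ}. If $X$ has index $m$ and degree $2m^2n$, then $\lambda^m$ is a Hauptmodul for the extension of $\Gamma_0(n)$ by its Fricke involution. The solutions of $\cD_3$ are spanned by $1,\tau,\tau^2$ times an algebraic multiple of a modular form of weight $2$. The threefold $(\CP^1)^3$ is modular as well, by Peters--Stienstra \cite{PS}.

Suppose that $X$ is modular and $P(w)\neq0$. The period ratio $\tau$, for any branch of $t$, is a ratio of independent solutions of $\cD_2$. It therefore extends to a local coordinate at $w$, with values in the upper half plane. It follows that $t$ is a local coordinate at $w$ with $t(w)\neq0,1$, and that $\gamma$ is holomorphic and non-zero there. So the curves $E_\lambda$ form a smooth family over an \'etale neighbourhood of $w$, with non-vanishing Kodaira--Spencer map and with Picard--Fuchs operator $\cD_2$. Our results hold for every branch.

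\subsection{The Hasse polynomial}

The next lemma is an explicit version, for these equations, of Katz's formula for the $p$-curvature \cite{Katz}. We need its exact normalisation, so we give a proof.

\begin{lem}
\label{lemHasse}
Let $X$ be modular. For almost all $p$, the polynomials in $\F_p[\lambda]$ of degree less than $p$ which are killed by $\cD_3$ are the multiples of a monic polynomial $H$ of degree $p-1$. Modulo the left ideal generated by $\cD_2$ over $\F_p[\lambda,1/P]$ we have
\begin{equation}
\label{eqCurv}
\pd^p\equiv-P^{(1-p)/2}\big(H\pd-\tfrac12H'\big).
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eqLeading}, a non-zero polynomial solution has degree $-1$ modulo $p$. This gives uniqueness.

Write $\pd^p\equiv b_1\pd+b_0$, and define a rational function $H$ by $b_1=-P^{(1-p)/2}H$. The operator $\pd^p$ is a linear endomorphism of the rank $2$ differential module defined by $\cD_2$, and it commutes with $\pd$. Its trace vanishes, since the equation for the Wronskian has the rational solution $P^{(p-1)/2}$. The trace is $2b_0+b_1'-b_1P'/2P$, and setting this to zero gives \eqref{eqCurv}. The condition that the right-hand side of \eqref{eqCurv} preserves the equation $\cD_2f=0$ is precisely $\cD_3H=0$. It remains to examine $H$ at the roots of $P$ and at infinity.

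By modularity all singularities of $\cD_2$ are regular. Let $y$ be the linear coordinate centred at a root of $P$, and let $\theta=y\pd$. Then $y^p\pd^p=\theta^p-\theta$ preserves the lattice spanned by $1$ and $\theta$. Hence $b_1$ has a pole of order at most $p-1$. If the root is multiple, this shows that $H$ is regular there.

At a simple root, $\theta$ acts on the fibre of the lattice with the distinct eigenvalues $0,\tfrac12\in\F_p$. So $\theta^p-\theta$ vanishes on the fibre, and $b_1$ has a pole of order at most $p-2$. The order of $H$ is then at least $-(p-3)/2$. It is also congruent modulo $p$ to one of the exponents $0,\tfrac12,1$ of $\cD_3$. The largest negative integer with this property is $-(p-1)/2$, so again $H$ is regular.

At infinity take $\theta=\lambda\pd$. Then $\lambda^{-2}\cD_2=(\theta+\tfrac12)^2+O(\lambda^{-1})$, so on the fibre $\theta^p-\theta=-(\theta+\tfrac12)$. Thus $b_1=-\lambda^{1-p}(1+O(\lambda^{-1}))$, and $H$ is monic of degree $p-1$.
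\end{proof}

Let $\PD$ be the ring of divided power series $\sum_jb_jz^j/j!$ over $k$. Both $\pd$ and $\psi\coloneqq\pd^p$ are derivations of this ring. The kernel of $\pd$ is $k$, and the kernel of $\psi$ consists of the polynomials of degree less than $p$.

\begin{lem}
\label{lemPsi}
Let $X$ be modular and $\delta\neq0$. For almost all $\fp$, the series
\[
s=\sum_{j\geq0}\Big(\int_XS_j\Big)\frac{z^{j+1}}{(j+1)!}\in\PD
\]
formed from \cref{propMain} satisfies $\cD_3s=0$ and $\psi s=-\delta^{-p}H$.
\end{lem}

\begin{proof}
The derivation of $\cD_3s=0$ above is valid in $\PD$. By \cref{propMain}, $\psi s$ is a polynomial of degree $p-1$ with leading coefficient $\delta^{-p}/(p-1)!=-\delta^{-p}$. It is killed by $\cD_3$ in $\PD$, since $\psi$ commutes with $\cD_3$. By \eqref{eqLeading} the polynomial $\cD_3\psi s$ has degree less than $p$, so it vanishes in $k[\lambda]$ too. The uniqueness argument of \cref{lemHasse} now applies.
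\end{proof}

\section{Complex multiplication}
\label{secCM}

\subsection{Two arithmetic results}

For an elliptic curve $E$ over a finite field $k$, let $F$ denote the $p$-linear Frobenius on $\HdR(E)$. Its kernel is the line $H^0(E,\Omega^1)$ of regular differentials, and its image is also a line.

\begin{thm}[{Katz \cite[Theorem 3.2]{Katz}}]
\label{thmKatz}
Suppose that $E$ is a fibre of a smooth family over a smooth curve, and that the Kodaira--Spencer map is non-zero at this fibre. Then the $p$-curvature of the Gauss--Manin connection is a non-zero nilpotent endomorphism of $\HdR(E)$, whose kernel is the image of $F$.\hfill$\qed$
\end{thm}

\begin{thm}[{Bost \cite[Theorem 2.3]{Bost}; see \cite[Section 7.4]{And}}]
\label{thmBost}
Let $E$ be an elliptic curve over a number field $K$. If a $K$-linear endomorphism $\varphi$ of $\HdR(E)$ commutes with $F$ modulo almost all primes of $K$, then it comes from an element of $\End(E)\otimes\Q$.\hfill$\qed$
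\end{thm}

Bost's theorem says that a Lie subalgebra of the Lie algebra of an algebraic group over $K$ is algebraic if almost all of its reductions are closed under $p$th powers. To obtain the stated form, recall that $\HdR(E)$ is the Lie algebra of the universal vector extension $E^\natural$, with $p$th power map $F$. The graph of $\varphi$ is therefore the Lie algebra of a subgroup of $E^\natural\times E^\natural$. So an integer multiple of $\varphi$ is induced by an endomorphism of $E^\natural$, or equivalently of $E$.

\subsection{Constructing the endomorphism}

\begin{thm}
\label{thmCM}
Let $X$ be modular, and let $L^\flat$ be a brane with $P(w)\neq0$. Put $\alpha=\sqrt{P(w)}/\delta$. Then $\alpha^2$ is a negative rational number, and $\End(E_w)\otimes\Q\cong\Q(\alpha)$.
\end{thm}

\begin{proof}
Since $P(c_1)=0$ in quantum cohomology, \cref{lemAKS} gives $\delta\neq0$. Let $K$ be a number field containing $\Q(\rho)$ and $\alpha$, over which the family $E_\lambda$ near $w$ is defined.

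Pair the recursion \eqref{eqRec} with $1,c_1,c_1^2,c_1^3$. Because $P(w)\neq0$, it determines the numbers $\int_XS_j$ from $S_0$, both over $K$ and modulo almost all primes. So the series in \cref{lemPsi} are the reductions of a single solution $s\in K[[z]]$ of $\cD_3$, with $s(w)=0$ and $s'(w)=1/\delta$. Solutions of $\cD_3$ are quadratic forms in solutions of $\cD_2$. As $s(w)=0$, we can therefore write
\[
s=f_1f_2,\qquad\cD_2f_1=\cD_2f_2=0,\qquad f_1(w)=0,\quad f_2(w)\neq0.
\]

Pairing $\gamma\,dx/y$ with horizontal sections of the Gauss--Manin connection identifies $\HdR(E_w)$ with the space of solutions of $\cD_2$ in $K[[z]]$. The regular differentials correspond to the multiples of $f_1$. Define $\varphi\in\End\HdR(E_w)$ by
\[
\varphi(f_1)=-\alpha f_1,\qquad\varphi(f_2)=\alpha f_2.
\]
We claim that $\varphi$ commutes with $F$ modulo almost every prime $\fp$ of $K$.

For almost all $\fp$, the same pairing identifies $\HdR(E_w\otimes k)$ with the solutions of $\cD_2$ in $\PD$, and identifies the $p$-curvature with $-\psi$. By \cref{thmKatz}, $\psi^2$ vanishes on these solutions and the kernel of $\psi$ is the image of $F$. \Cref{lemPsi} then gives
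\[
0=\psi^2s=2\,\psi f_1\cdot\psi f_2.
\]
A non-zero solution of $\cD_2$ vanishes to order at most $1$ at $w$, so one of the two factors is zero. In other words, the image of $F$ is spanned by $f_1$ or by $f_2$.

Let $m$ be the order of vanishing of $H$ at $w$. It is at most $2$, since $\cD_3H=0$. If $\psi f_i=0$ then \eqref{eqCurv} gives $2Hf_i'=H'f_i$, so $m$ is twice the order of vanishing of $f_i$. Thus $m=2$ if the image of $F$ is spanned by $f_1$, and $m=0$ if it is spanned by $f_2$.

On the other hand, applying \eqref{eqCurv} to each factor of $s$ and using \cref{lemPsi} we obtain
\[
P^{(1-p)/2}(Hs'-H's)=\delta^{-p}H.
\]
The coefficient of $z^m$ in this identity reads $P(w)^{(1-p)/2}(1-m)\delta^{-1}=\delta^{-p}$, that is
\[
\alpha^p=(1-m)\alpha.
\]
In both cases, therefore, $\varphi$ acts on the image of $F$ as multiplication by $\alpha^p$. Hence $\varphi Ff_2=\alpha^pFf_2=F\varphi f_2$. Both $\varphi F$ and $F\varphi$ kill $f_1$, so the claim follows.

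By \cref{thmBost}, $\varphi$ lies in $\End(E_w)\otimes\Q$. It is non-zero and has trace zero, so this algebra is an imaginary quadratic field in which $\varphi$ is purely imaginary. Since $\varphi^2=\alpha^2$, the theorem follows.
\end{proof}

For a real brane $\delta$ is rational, which gives the last sentence of \cref{mCM}.

\begin{rmk}
Here is a heuristic reading, which is not used in any proof. The mirror of $X$ is a pencil of K3 surfaces, generically of Picard number $19$. A narrow homology sphere should correspond to a rigid rational curve in the fibre over $w$, with period $s$. This curve raises the Picard number of the fibre to $20$.
\end{rmk}

\subsection{Finiteness}

We use the following facts from class field theory \cite{Cox}. If $E$ has complex multiplication by an order $\mathcal O$ in $K_0$, then $K_0(j(E))$ is the ring class field of $\mathcal O$. It is a generalised dihedral extension of $\Q$, and its Galois group over $K_0$ is the class group of $\mathcal O$. Its maximal subfield abelian over $\Q$ is the genus field, whose Galois group has exponent $2$.

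\begin{thm}
\label{thmFinite}
If $X$ is modular then $w$ takes only finitely many values on branes in $X$. Outside a finite set of characteristics depending only on $X$, the reduction of every brane with $P(w)\neq0$ is narrow.
\end{thm}

\begin{proof}
We may assume $P(w)\neq0$. The function $j(E_\lambda)$ is non-constant and algebraic over $\Q(\lambda)$, of degree $n$ say. So $j(E_w)$ has degree at most $n$ over the abelian field $\Q(w)$. By \cref{thmCM} it generates a ring class field over $\Q(\alpha)$, and this must have degree at most $n$ over its genus field.

An order of discriminant $-\Delta$ has class number $\Delta^{1/2+o(1)}$ by Siegel's theorem \cite{Sie}, and has $\Delta^{o(1)}$ genera. Only finitely many orders therefore have at most $n$ classes per genus. This leaves finitely many possibilities for $j(E_w)$, and hence for $w$. The second statement follows from \cref{lemAKS}, since $P(w)$ takes finitely many non-zero values.
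\end{proof}

\subsection{Worked example: homogeneous Lagrangians}
\label{sscExamples}

The Platonic Lagrangians are $\mathrm{SU}(2)$-orbits in $\CP^3$, the quadric, $V_5$ and $V_{22}$, associated to the triangle, tetrahedron, octahedron and icosahedron. The first is the Chiang Lagrangian. For the trivial character, $|w|$ is the number of vertices \cite{EL,SmPlat}. The Lagrangian $\mathrm{SO}(3)\subset(\CP^1)^3$, with its standard spin structure, has $w=3$ \cite{SmCase}. We obtain the following table. In the second and fourth rows, the inequality $P(w)\leq0$ forces the sign of $w$.
\[
\begin{array}{c|c|c|c|c}
X&P(\lambda)&w&P(w)&\End(E_w)\otimes\Q\\ \hline
\CP^3&\lambda^4-256&\pm3&-5^2\cdot7&\Q(\sqrt{-7})\\
\text{quadric}&\lambda^4-108\lambda&4&-4^2\cdot11&\Q(\sqrt{-11})\\
V_5&\lambda^4-44\lambda^2-16&\pm6&-4^2\cdot19&\Q(\sqrt{-19})\\
V_{22}&(\lambda+4)(\lambda^3-8\lambda^2-56\lambda-76)&12&-8^2\cdot43&\Q(\sqrt{-43})\\
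(\CP^1)^3&(\lambda^2-4)(\lambda^2-36)&3&-3^2\cdot15&\Q(\sqrt{-15})
\end{array}
\]

\section{Projective space}
\label{secCP3}

Let $X=\CP^3$, so that $P=\lambda^4-256$ and $\cD_3=\lambda(\pd\lambda)^3-256\,\pd^3$. In the parametrisation \eqref{eqHaupt} we have the classical formulae
\[
j(\tau)=\frac{(h+256)^3}{h^2}\qquad\text{and}\qquad j(2\tau)=\frac{(h+16)^3}{h}.
\]
The quadratic equation \eqref{eqHaupt} for $h$ has discriminant $\lambda^4P(\lambda)$. At $\lambda=w$ we therefore have
\begin{equation}
\label{eqj}
j(\tau),\ j(2\tau)\in\Q\big(w,\sqrt{P(w)}\big),\qquad j(\tau)+j(2\tau)=w^8-207w^4+3456.
\end{equation}

\subsection{Excluding the eigenvalues}

\Cref{thmCM} says nothing when $P(w)=0$, so we treat that case first.

\begin{lem}
\label{lemFour}
No real brane in $\CP^3$ has $w=\pm4$.
\end{lem}

\begin{proof}
Suppose first that $w=\pm4$ and $\delta\neq0$. Take $s\in\PD$ as in \cref{lemPsi}. The expression
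\[
P(2ss''-s'^2)+P'ss'+4Qs^2
\]
has derivative $2s\,\cD_3s=0$, so it is constant. Apply the derivation $\psi$, which kills polynomials, and evaluate at $w$. Since $P(w)=s(w)=0$, we get $P'(w)\,s'(w)\,(\psi s)(w)=0$. Hence $H(w)=0$ for almost all $p$.

We show that this fails whenever $p=8n+1$. Direct substitution in $\cD_3$ gives
\[
H=\sum_{4i<p}\frac{(4i)!}{(i!)^4}\,\lambda^{p-1-4i}.
\]
Clausen's identity says that
\[
\sum_{i\geq0}\frac{(4i)!}{(i!)^4}\Big(\frac{y}{256}\Big)^i={}_2F_1\big(\tfrac18,\tfrac38;1;y\big)^2.
\]
Modulo $p$ we have $\tfrac18\equiv-n$ and $\tfrac38\equiv-3n$, so in degrees below $p$ the hypergeometric series agrees with the polynomial $\sum_i\binom ni\binom{3n}{i}y^i$. Squaring and setting $y=1$ gives
\[
H(\pm4)=\binom{4n}{n}^2\neq0\quad\text{in }\F_p.
\]
There are infinitely many such primes, so we have a contradiction.

Now suppose that $w=\pm4$ and $\delta=0$. Work with $\Z/2$-graded Floer cohomology at $T=1$, so that $HF^0(L^\flat,L^\flat;\R)=\R$. Let $\mathbb T$ be the Clifford torus with the real local system $\pm(1,1,1)$. This is a critical point of its potential, with critical value $w$ and definite Hessian. The algebra $\mathcal C=HF^*(\mathbb T,\mathbb T;\R)$ is thus the Clifford algebra of a definite ternary form \cite{Cho}. Its even part is the quaternions, and it has an invertible odd element.

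Over $\C$, the torus $\mathbb T$ split-generates the $w$-summand of the Fukaya category \cite[Corollary 2.19]{She}. Since $\mathcal C$ is semisimple, it follows that the natural map
\[
HF^0(L^\flat,L^\flat;\R)\to\End^0_{\mathcal C}\,HF^*(\mathbb T,L^\flat;\R)
\]
is an isomorphism after complexification, and hence is an isomorphism. But the target is a matrix algebra over the quaternions, so its dimension is divisible by $4$. This is again a contradiction.
\end{proof}

\subsection{Disc counts and torsion}

\begin{thm}
\label{thmCP3}
Every real brane in $\CP^3$ has $w\in\{0,\pm3\}$, and is narrow over every field whose characteristic is not $2$, $5$ or $7$.
\end{thm}

\begin{proof}
By \cref{lemFour} and \cref{thmCM}, $w$ is an integer with $w^4<256$, and $E_w$ has complex multiplication by an order in $K_0=\Q(\sqrt{w^4-256})$. By \eqref{eqj} its $j$-invariant lies in $K_0$, so $K_0$ has class number one. For $w=\pm1$ and $w=\pm2$ the field is $\Q(\sqrt{-255})$ and $\Q(\sqrt{-15})$ respectively, and both have even class number by genus theory. The remaining values give $P(0)=-2^8$ and $P(\pm3)=-5^2\cdot7$, so the last assertion follows from \cref{lemAKS}.
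\end{proof}

To bound the torsion primes we apply \cref{thmCM} to non-trivial characters.

\begin{thm}
\label{thmH1}
If $L\subset\CP^3$ is a Lagrangian rational homology sphere, then no prime $\ell>7$ divides $|H_1(L;\Z)|$.
\end{thm}

\begin{proof}
Suppose that $\ell$ does divide it. We shall show that $L$, with the trivial character, is not narrow over $\F_\ell$. This contradicts \cref{thmCP3}. Write $d_1$ and $d_2$ for the differentials in the Oh spectral sequence over $\F_\ell$.

We first show that $d_1b=0$ for every $b\in H^1(L;\F_\ell)$. Let $\zeta$ be a primitive $\ell$th root of unity, and let $w_n\in\Z[\zeta]$ be the disc count for the character $\zeta^{nb}$. By the description of $d_1$ in \cref{sscPearl},
\begin{equation}
\label{eqTaylor}
w_n\equiv w_0\pm n(\zeta-1)\,d_1b\mod(\zeta-1)^2,
\end{equation}
with a sign independent of $n$. As $\ell-1$ does not divide $8$, we can choose $n\in\F_\ell^\times$ with $n^8\neq1$. Let $\sigma$ be an automorphism of $\overline\Q$ sending $\zeta$ to $\zeta^n$.

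We claim that $\sigma^4$ fixes $w_1^4$. This is clear if $w_1^4=256$. Otherwise \cref{thmCM} applies, and $\sqrt{P(w_1)}=\alpha\delta$ lies in the abelian field $\Q(\zeta,\alpha)$. By \eqref{eqj}, so do the singular moduli $j(\tau)$ and $j(2\tau)$. They therefore lie in genus fields, and are fixed by $\sigma^2$. The second formula in \eqref{eqj} shows that $\sigma^2$ sends $w_1^4$ to itself or to $207-w_1^4$, and the claim follows.

The only fourth roots of unity in $\Q(\zeta)$ are $\pm1$, so $\sigma^4w_1=\pm w_1$. Hence $w_{n^8}=\sigma^8w_1=w_1$, and \eqref{eqTaylor} gives $d_1b=0$.

Next, every class in $H^2(L;\F_\ell)$ lifts to $H^2(L;\Z)$, because $H^3(L;\Z)$ is torsion-free. The differential $d_1$ is defined over $\Z$, and $H^1(L;\Z)=0$, so $d_1$ vanishes on $H^2(L;\F_\ell)$ too. The differential $d_2$ vanishes on $H^1$ and $H^2$ for degree reasons. Finally $H^1(L;\F_\ell)\neq0$, so by Poincar\'e duality $H^3(L;\F_\ell)$ is spanned by a product of classes of degrees $1$ and $2$. The Leibniz rule now shows that the spectral sequence degenerates, so $L$ is not narrow over $\F_\ell$.
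\end{proof}

\end{document}
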